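# Liouville theorems for elliptic systems with unequal inhomogeneous or controlled diffusions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study positive solutions of elliptic systems in which each component has its own linear or Isaacs operator. For a large class of systems, cooperative or not, we prove a Liouville theorem up to the Sobolev exponent of an effective dimension. This exponent is optimal for given ellipticity constants. For linear operators of arbitrary anisotropy, we show that the optimal exponent for cooperative systems drops to $n/(n-2)$. We also show that the Lane–Emden conjecture fails for two constant coefficient operators arbitrarily close to the Laplacian. The Liouville theorems yield a priori bounds and existence in bounded domains.

## 1. Introduction

Sirakov and Montaru [SM], following [MSS], studied the system

$$
-F_1(D^2u)=uv^p(av^q-cu^q),\qquad -F_2(D^2v)=vu^p(bu^q-dv^q) \tag{1}
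$$

in the case $F_1=F_2$. We shall assume

$$
a,b>0,\qquad c,d\ge0,\qquad ab>cd,\qquad 0\le p\le q,\qquad q>0. \tag{2}
$$

This range of exponents contains their three main models:

- (i) $p=0$, $q=1$: symbiotic Lotka–Volterra systems;
- (ii) $p=0$, $q=2$: cubic Schrödinger systems;
- (iii) $p=q=1$: a noncooperative system from chemistry.

Throughout, $n\ge2$, solutions are viscosity solutions, and the operators are Isaacs operators:

$$
F(X)=\sup_\alpha\inf_\beta\operatorname{tr}(A^{\alpha\beta}X),\qquad \lambda I\le A^{\alpha\beta}\le\Lambda I. \tag{3}
$$

Linear operators arise by freezing the coefficients of a heterogeneous medium. Nonlinear ones describe controlled diffusions.

Different species need not diffuse in the same way, and our purpose is to treat $F_1\ne F_2$. The components are then no longer proportional, so the reduction to one equation in [SM] is lost. Even for two linear operators there is in general no common Kelvin transform.

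Let us recall what is known. For the Laplacian, the theorem of Gidas and Spruck [GS] was extended to cooperative systems by de Figueiredo and Felmer [FF] and by Reichel and Zou [RZ], using Kelvin transforms. For Isaacs operators, the explicit nonexistence ranges in the literature concern supersolutions [CL, QS, AS, SM] or radial solutions [FQ, MNP]. Going beyond the supersolution range is singled out as an open problem in [SM]. Set

$$
N=1+(n-1)\Lambda/\lambda .
$$

For $F_1=F_2$, the range obtained in [SM] for all operators (3) is $(N-2)(p+q)\le2$.

**Theorem 1.1.** *Assume (2), and let $F_1,F_2$ be any two operators as in (3). If*
$$(N-2)(p+q)<4,$$
*then (1) has no positive solution in $\mathbb R^n$. If $(N-2)(p+q)=4$, it has one for suitable operators (3). If $F_1,F_2$ are maximal Pucci operators, with arbitrary constants, nonexistence holds for $(n-2)(p+q)<4$.*

No growth condition is imposed on the solutions. The result extends to any number of equations (Theorem 2.1).

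A single linear operator is the Laplacian in suitable coordinates. One might therefore expect the Sobolev exponent $(n+2)/(n-2)$ to persist when all the operators are linear. In fact only the supersolution range survives. Consider

$$
-L_iu_i=f_i(u_1,\dots,u_k)\quad\text{in }\mathbb R^n,\qquad i=1,\dots,k, \tag{4}
$$

where $L_i=\operatorname{tr}(A_iD^2\,\cdot)$ with constant $A_i>0$, and

$$
f_i:(0,\infty)^k\to(0,\infty)\ \text{ is nondecreasing},\qquad f_i(\theta\xi)\le\theta^\sigma f_i(\xi)\ \text{ for }\theta\ge1. \tag{5}
$$

**Theorem 1.2.** *Let $n\ge3$ and $\sigma>1$. Some system (4)–(5) has a positive solution if and only if $\sigma>n/(n-2)$. In that case the solution can be taken bounded.*

The examples in Theorem 1.2 have many equations and specially constructed nonlinearities. But the classical threshold already fails for the Lane–Emden system

$$
-F_1(D^2u)=v^p,\qquad -F_2(D^2v)=u^q,\qquad p,q>0. \tag{6}
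$$

For $F_1=F_2=\Delta$, the Lane–Emden conjecture asserts that (6) has no positive entire solution if

$$
\frac n{p+1}+\frac n{q+1}>n-2 . \tag{7}
$$

A proof was recently given in [O].

**Theorem 1.3.**

*(a) For any operators (3), system (6) has no positive solution in $\mathbb R^n$ if $(N-2)(\max\{p,q\}-1)<4$, or if $\sqrt{pq}<(N+3)/(N-1)$.*

*(b) Let $n\ge5$ and $L_\pm=\Delta\pm\varepsilon(\partial_{11}-\partial_{22})$. For every small $\varepsilon\neq0$ there are $p,q$ satisfying (7) and $pq>1$ such that*
$$-L_+u=v^p,\qquad -L_-v=u^q$$
*has a positive solution in $\mathbb R^n$ which tends to zero at infinity.*

Finally, let $\Omega$ be a bounded $C^2$ domain and consider

$$
\begin{cases}
-\mathcal F_1[u]=u\,\big(a(x)v^q-c(x)u^q+h_1(x)\big)&\text{in }\Omega,\\
-\mathcal F_2[v]=v\,\big(b(x)u^q-d(x)v^q+h_2(x)\big)&\text{in }\Omega,\\
u=v=0&\text{on }\partial\Omega .
\end{cases} \tag{8}
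$$

Here $\mathcal F_i[u]=\sup_\alpha\inf_\beta\big(\operatorname{tr}(A_i^{\alpha\beta}(x)D^2u)+b_i^{\alpha\beta}(x)\cdot Du\big)$, with ellipticity constants $\lambda,\Lambda$ and uniformly bounded, uniformly Lipschitz coefficients. The functions $a,b,c,d,h_i$ are continuous in $\overline\Omega$, satisfy (2) there, and $h_i\le0$.

**Theorem 1.4.** *Assume that either $q<4\lambda/(n\Lambda)$, or $(N-2)q<4$ and the principal parts of $\mathcal F_1,\mathcal F_2$ are rotationally invariant at each point of $\partial\Omega$. Then the positive solutions of (8) are uniformly bounded, and at least one exists.*

The optimality in Theorem 1.1 refers to the class (3). We do not determine the best exponent for each individual pair of operators.

The nonexistence proofs use a modulus of continuity common to all the functions $\log u_i$. We flatten it until it is attained at two points, and compare the equations at these points with unequal weights. Two-point arguments of this kind come from Ishii and Lions [IL] and Andrews and Clutterbuck [AC]. Unequal weights appear in the Wasserstein estimates of Kuwada [K] and in the parabolic Harnack inequalities of [AHS, JL]. For the Laplacian our argument amounts to moving spheres about all centres at once, and the exponent $(n+3)/(n-1)$ is known from Bernstein's method [BGV].

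Section 2 states the general theorems, and Section 3 contains preliminary estimates. Section 4 gives the two-point principle, from which Section 5 derives the Liouville theorems. Theorems 1.2 and 1.3(b) are proved in Section 6, and Theorem 1.4 in Section 7.

## 2. More general results and Liouville theorems

### 2.1. Hypotheses

We consider positive solutions of

$$
-F_i(D^2u_i)=u_i\,V_i(w),\qquad w=(\log u_1,\dots,\log u_k), \tag{9}
$$

where $V:\mathbb R^k\to\mathbb R^k$. We fix $\sigma>1$, weights $\gamma_i>0$ and constants $C_0,\rho>0$, and assume:

- **(V1)** If $|s_j-t_j|\le\gamma_j\theta$ for all $j$ and $s_i-t_i=\gamma_i\theta$, then $V_i(s)\le\mu V_i(t)$ for some $\mu\in[1,e^{(\sigma-1)\gamma_i\theta}]$.
- **(V2)** $V$ is locally Lipschitz and $|DV|\le C_0|V|$ almost everywhere.
- **(V3)** $V_i(t)\ge-C_0e^{\rho(t_i-s_i)}\big(|V(s)|+|V(t)|\big)$ for all $s,t$.

Condition (V1) says that the system has degree at most $\sigma$, and (V3) that absorption is superlinear. By (V2), $V$ vanishes either everywhere or nowhere. We call $V$ *cooperative* if $V_i$ is nondecreasing in $s_j$ for $j\ne i$.

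In the following examples the weights are $1$ unless stated otherwise.

1. *System (1) under (2), with $\sigma=p+q+1$.* Replace $(u,v)$ by $(e^\theta u,e^\eta v)$ with $|\eta|\le\theta$. The new value of $V_1=v^p(av^q-cu^q)$ is at most $e^{p\eta+q\theta}$ times the old one, which gives (V1). By (2), $V$ has no zero in the closed quadrant other than the origin, so $|V|\asymp(u+v)^{p+q}$. This gives (V2), and (V3) with $\rho=q$.

2. *Systems of $k$ species*, $V_i=\sum_jb_{ij}u_j^q$, with $\sigma=q+1$. We require that $b_{ij}\ge0$ for $i\ne j$, and that $(b_{ij})$ annihilates no nonzero nonnegative vector.

3. *Positive right-hand sides $f_i$*, monotone or not, such that $f_i(\xi)\le\theta^\sigma f_i(\eta)$ whenever $\theta^{-1}\eta\le\xi\le\theta\eta$. This includes (5).

4. *System (6)*, with any $\sigma\ge\max\{p,q\}$, or with any $\sigma\ge\sqrt{pq}$ and weights $(\sqrt p,\sqrt q)$.

We say that a compact set $\mathcal A$ of positive definite matrices *dominates* $F$ if

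$$
F(X)-\mu F(Y)\le\max_{A\in\mathcal A}\operatorname{tr}\big(A(X-\mu Y)\big)\qquad\text{whenever }X\le Y,\ \mu\ge1. \tag{10}
$$

This holds if $\mathcal A$ contains the matrices in (3). The maximal Pucci operator $\mathcal M^+(X)=\lambda\operatorname{tr}X+(\Lambda-\lambda)\operatorname{tr}X^+$ is dominated by $\{\lambda I\}$, because $\operatorname{tr}X^+\le\mu\operatorname{tr}Y^+$.

The *effective dimension* of $\mathcal A$ is

$$
N(\mathcal A)=\max_{A\in\mathcal A}\frac{\operatorname{tr}A}{\lambda_{\min}(A)} .
$$

Let $\Gamma$ be $\mathbb R^n\setminus\{0\}$ or $\mathbb R^n_+$. We call $\alpha>0$ *admissible in $\Gamma$* if there is a positive, $(-\alpha)$-homogeneous $\Phi\in C^2(\Gamma)$, vanishing continuously on $\partial\Gamma\setminus\{0\}$, such that

$$\operatorname{tr}(AD^2\Phi)\ge0\qquad\text{for all }A\in\mathcal A .$$

Taking $\Phi=|x|^{-\alpha}$ shows that every positive $\alpha\ge N(\mathcal A)-2$ is admissible in $\mathbb R^n\setminus\{0\}$. By [ASS1, ASS2] and the Evans–Krylov theorem, the scaling exponents $\alpha^*$ (if positive) and $\alpha^+$ of the concave operator $\min_{A\in\mathcal A}\operatorname{tr}(A\,\cdot)$ are admissible in $\mathbb R^n\setminus\{0\}$ and $\mathbb R^n_+$ respectively. For $\mathcal A=\{\lambda I\le A\le\Lambda I\}$ one has $N(\mathcal A)=N$ and, by [L], $\alpha^+\le n\Lambda/\lambda-1$.

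From now on $\mathcal A$ dominates $F_1,\dots,F_k$ and $V$ satisfies (V1)–(V3).

### 2.2. The whole space

**Theorem 2.1.** *Assume $V\not\equiv0$ and one of the following:*

*(a) the weights are equal and $(N(\mathcal A)-2)(\sigma-1)<4$;*

*(b) $(\alpha+1)(\sigma-1)<4$ for some $\alpha$ admissible in $\mathbb R^n\setminus\{0\}$.*

*Then every positive solution of (9) in a domain $\Omega$ satisfies*
$$|V(w(x))|\le C\operatorname{dist}(x,\partial\Omega)^{-2},$$
*with $C$ independent of $u$ and $\Omega$. In particular, (9) has no positive solution in $\mathbb R^n$.*

For a concave Hamilton–Jacobi–Bellman operator, with no symmetry assumed, (b) gives the range $\sigma<1+4/(\alpha^*+1)$. This exceeds the supersolution range $\sigma\le1+2/\alpha^*$ whenever $\alpha^*>1$.

### 2.3. The half-space

**Theorem 2.2.** *Let $V\not\equiv0$ be cooperative, and assume one of the following:*

*(a) $(\alpha+1)(\sigma-1)<4$ for some $\alpha$ admissible in $\mathbb R^n_+$;*

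*(b) the $F_i$ are rotationally invariant and Theorem 2.1 applies.*

*Then (9) has no positive solution in $\mathbb R^n_+$, vanishing on the boundary, for which $u$ and $V(w)$ are bounded.*

## 3. Preliminaries

We use freely the Harnack and weak Harnack inequalities, the strong maximum principle, Hopf's lemma, stability of viscosity solutions, and interior and boundary $C^{1,\alpha}$ estimates [CC, SS].

We also use the boundary Harnack inequality [S]. If $\varphi\ge0$ satisfies $\mathcal M^-(D^2\varphi)\le M\varphi$ and $\mathcal M^+(D^2\varphi)\ge-M\varphi$ in $B_8^+$, and vanishes on $\{x_n=0\}$, then

$$
C^{-1}x_n\varphi(e_n)\le\varphi(x)\le Cx_n\varphi(e_n)\quad\text{in }B_4^+ . \tag{11}
$$

(Passing to $e^{x_{n+1}}\varphi$ turns the zero order terms into gradient terms.)

If $u$ solves (9), its *normalization* $\hat u_i(x)=u_i(x_0+rx)/u_i(x_0)$ solves (9) with $\hat V=r^2V(w(x_0)+\cdot)$. This nonlinearity satisfies (V1)–(V3) with the same constants.

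**Lemma 3.1.** *Consider a sequence of normalizations with $|\hat V(\hat w)|\le M$. Suppose their domains eventually contain each compact subset of a domain $D\ni0$. Then a subsequence converges in $C^1_{\rm loc}(D)$ to a positive solution of (9), whose nonlinearity is the locally uniform limit of the $\hat V$. Conditions (V1)–(V3) and cooperativity pass to the limit.*

*Proof.* Since $\hat u_i(0)=1$, Harnack's inequality gives local upper and lower bounds, and the $C^{1,\alpha}$ estimates give compactness. Since $|\hat V(0)|\le M$, (V2) makes the $\hat V$ locally equi-Lipschitz. All the conditions listed are closed under locally uniform convergence. ∎

Let $(D,\Gamma)$ be $(\mathbb R^n,\mathbb R^n\setminus\{0\})$ or $(\mathbb R^n_+,\mathbb R^n_+)$. We call a positive solution in $D$ *tame* if $V(w)$ is bounded and $u$ vanishes continuously on $\partial D$.

**Lemma 3.2.** *If $u$ is tame, then*
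$$
w_i(x)-w_i(y)\le C\log(1+|x-y|)\qquad\text{for }x,y\in D,\ y-x\in\Gamma. \tag{12}
$$
*If $D=\mathbb R^n_+$, there is also $\delta>0$ such that $\partial_nu_i>0$ for $0<x_n<\delta$.*

*Proof.* **Short distances.** Harnack's inequality and the gradient estimate give $|Dw|\le C_\delta$ at distance at least $\delta$ from $\partial D$.

Near a boundary point, translated to the origin, put $\hat u_j=u_j/u_j(e_n)$. By (11), $\hat u_j\asymp x_n$ in $B_4^+$, and $\hat u_j$ is bounded in $C^{1,\alpha}(\overline{B_3^+})$. Hence $\partial_n\hat u_j>0$ in a strip of uniform width. By (V2), the gradient of the right-hand side $\hat u_iV_i(w)$ is bounded in $B_3^+$ by

$$C|D\hat u_i|+C\hat u_i\sum_j|D\hat u_j|/\hat u_j\le C .$$

The tangential difference quotients of $\hat u_i$ are therefore bounded, satisfy Pucci inequalities with bounded right-hand sides, and vanish on $\{x_n=0\}$. So they are $O(x_n)$.

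Thus the tangential derivatives of $w_i$ are bounded in $D$, and $\partial_nw_i\ge-C$. This proves (12) for $|x-y|\le2$.

**Long distances.** Let $d=|x-y|\ge2$. In the half-space we have $x_n<y_n$, so (11) reduces the proof to the case $x_n,y_n\ge1$.

By (V3) with $s=w(x)$, we have $V_i(w)\ge-C(u_i/u_i(x))^\rho$ in $D$. Set $\ell=d^{-2/\rho}u_i(x)$ and $\varphi=\min\{u_i,\ell\}$. Then

$$\mathcal M^-(D^2\varphi)\le Cd^{-2}\varphi\ \text{ in }D,\qquad\varphi\ge c\ell\ \text{ in }B_{1/4}(x).$$

The weak Harnack inequality applies to $\varphi$ uniformly on balls of radius at most $d$ whose doubles lie in $D$. Join $x$ to $y$ by a Harnack chain of at most $C\log d$ such balls, with radii first increasing and then decreasing geometrically. This gives $u_i(y)\ge d^{-C}\ell$, and (12) follows. ∎

## 4. A two-point maximum principle

We call a positive $\omega\in C^2(\Gamma)$ a *barrier* if it has the following two properties.

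- **(B1)** $\omega$ increases along rays, with limit $0$ at the origin. It tends to $+\infty$ on $\partial\Gamma\setminus\{0\}$, and it is even if $D=\mathbb R^n$. Moreover $\omega(z)\ge c\min\{|z|^{b_1},|z|^{b_2}\}$ for some $c>0$ and $b_1,b_2\in(0,1)$.

- **(B2)** Put $\omega_i=\gamma_i\omega$. For all $i$, $z\in\Gamma$, $A\in\mathcal A$ and $1\le m\le e^{(\sigma-1)\omega_i(z)/2}$,
$$
(m-1)^2\operatorname{tr}(AD^2\omega_i)+4m\,\frac{D^2\omega_i\,z\cdot z}{A^{-1}z\cdot z}-(m^2-1)\,AD\omega_i\cdot D\omega_i<0. \tag{13}
$$

If $\omega$ is a barrier, so is $\omega(\ell\,\cdot)$ for every $\ell>0$.

**Proposition 4.1.** *Assume that a barrier exists, and that $V$ is cooperative if $D=\mathbb R^n_+$. Then every tame solution satisfies $u(x)\le u(y)$ whenever $x,y\in D$ and $y-x\in\Gamma$.*

*Proof.* By (12) and (B1), for large $\ell$ we have

$$
w_i(x)-w_i(y)\le\omega_i(\ell(y-x))\qquad\text{for all }i\text{ and all such }x,y. \tag{14}
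$$

It suffices to show that the infimum of these $\ell$ is zero. Suppose not. After dilating $\omega$, we may assume that the infimum is $1$.

**Step 1. A touching pair.** There are $\ell_j\uparrow1$, an index $i$, and points $x_j$ and $y_j=x_j+z_j$ at which (14) fails for $\ell=\ell_j$. By (12) and (B1), the $z_j$ stay in a compact subset of $\Gamma$. So we may assume $z_j\to z\in\Gamma$.

In the half-space, $(y_j)_n\ge c>0$. If $(x_j)_n\le1$, then (11) and Harnack's inequality give

$$u_i(y_j)\le u_i(x_j)\le C(x_j)_n\,u_i(y_j).$$

Hence the $x_j$ stay away from the boundary.

Normalize at $x_j$ with $r=1$, apply Lemma 3.1, and keep the notation $w,V$ for the limit. Then (14) holds with $\ell=1$ in the limit domain, and

$$w_i(0)-w_i(z)=\omega_i(z).$$

**Step 2. The nonlinearity.** We claim that

$$
V_i(w(0))\le m^2V_i(w(z))\qquad\text{for some }1\le m\le e^{(\sigma-1)\omega_i(z)/2}. \tag{15}
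$$

In $\mathbb R^n$, evenness of $\omega$ gives $|w_l(0)-w_l(z)|\le\gamma_l\omega(z)$ for all $l$, so (V1) applies. In the half-space we only know that $w_l(0)\le s_l:=w_l(z)+\gamma_l\omega(z)$. But then $V_i(w(0))\le V_i(s)$ by cooperativity, and (V1) applies to $s$.

**Step 3. The operator.** The function $w_i$ solves

$$F_i(D^2w_i+Dw_i\otimes Dw_i)+V_i(w)=0,$$

and $w_i(x)-w_i(y)-\omega_i(y-x)$ has an interior maximum at $(0,z)$. Put $B=D^2\omega_i(z)$ and $E=D\omega_i(z)\otimes D\omega_i(z)$. For each $\epsilon>0$, the Crandall–Ishii lemma [CIL, Theorem 3.2] gives symmetric matrices $X,Y$ such that

$$F_i(X+E)\ge-V_i(w(0)),\qquad F_i(Y+E)\le-V_i(w(z)),$$

$$
X\xi\cdot\xi-Y\eta\cdot\eta\le(B+2\epsilon B^2)(\xi-\eta)\cdot(\xi-\eta)\qquad\text{for all }\xi,\eta\in\mathbb R^n. \tag{16}
$$

In particular $X\le Y$. By (15) and (10), there is $A\in\mathcal A$ with

$$
0\le F_i(X+E)-m^2F_i(Y+E)\le\operatorname{tr}\big(A(X-m^2Y)\big)-(m^2-1)\operatorname{tr}(AE). \tag{17}
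$$

Let $\xi_1,\dots,\xi_n$ be orthonormal for the scalar product $A^{-1}\xi\cdot\eta$, with $\xi_1$ parallel to $z$. Then $A=\sum_l\xi_l\otimes\xi_l$. Apply (16) to $(\xi_1,-m\xi_1)$, and to $(\xi_l,m\xi_l)$ for $l\ge2$. Adding these inequalities gives

$$
\operatorname{tr}\big(A(X-m^2Y)\big)\le(m-1)^2\operatorname{tr}(AB)+4m\frac{Bz\cdot z}{A^{-1}z\cdot z}+C\epsilon .
$$

Since $\mathcal A$ is compact, this and (17) contradict (13) for small $\epsilon$. ∎

## 5. Liouville theorems in the whole space and in a half-space

### 5.1. Construction of barriers

**Lemma 5.1.** *Under hypothesis (a) of Theorem 2.1 there is a barrier in $\mathbb R^n\setminus\{0\}$.*

*Proof.* We may take $\gamma_i=1$, and we write $N=N(\mathcal A)$. Set

$$\gamma=\frac4{\sigma-1},\qquad\beta=\frac{N-1}{\gamma+1}.$$

The hypothesis says exactly that $\beta<1$. Fix $0<\eta<1-\beta$, and define $\theta(r)$ by

$$r\theta'=g(\theta):=\beta\tanh\theta+\eta\theta,\qquad\theta(1)=1 .$$

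Let $\omega=\gamma\theta(|z|)$. Since $\eta\theta\le g(\theta)\le(\beta+\eta)\theta$, condition (B1) holds. Also

$$\omega'=\gamma g/r>0,\qquad\omega''=\gamma g\,(g'-1)/r^2<0 .$$

Put $e=z/r$, $a_1=Ae\cdot e$ and $a_2=(A^{-1}e\cdot e)^{-1}$. The left-hand side of (13) equals

$$(m-1)^2\big[a_1\omega''+(\operatorname{tr}A-a_1)\omega'/r\big]+4ma_2\omega''-(m^2-1)a_1\omega'^2 .$$

This is nonincreasing in $a_1$ and $a_2$, both of which are at least $\operatorname{tr}A/N$. With $\tau=(m-1)/(m+1)$, it is therefore at most

$$\frac{\operatorname{tr}A}{N}\,(m+1)^2\,\frac{\gamma g}{r^2}\,\big[g'-1+(N-1)\tau^2-\gamma g\tau\big].$$

Since $1\le m\le e^{2\theta}$, we have $0\le\tau\le T:=\tanh\theta$. The bracket is convex in $\tau$ and negative at $\tau=0$. At $\tau=T$ it is at most

$$\beta(1-T^2)+\eta-1+(N-1)T^2-\gamma\beta T^2=\beta+\eta-1<0 .$$

This proves (B2). ∎

**Lemma 5.2.** *If $\alpha$ is admissible in $\Gamma$ and $(\alpha+1)(\sigma-1)<4$, there is a barrier in $\Gamma$, for any weights.*

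*Proof.* If $D=\mathbb R^n$, replace $\Phi$ by $\Phi(z)+\Phi(-z)$. Choose $\beta\in(0,1)$ with $(1+\alpha/\beta)(\sigma-1)\le4$, and let $\omega=\Phi^{-\beta/\alpha}$. This function is $\beta$-homogeneous and satisfies (B1).

The inequality for $\Phi$ becomes

$$\omega_i\operatorname{tr}(AD^2\omega_i)\le(1+\alpha/\beta)\,AD\omega_i\cdot D\omega_i .$$

Moreover,

$$\frac{m-1}{m+1}\le\tanh\frac{(\sigma-1)\omega_i}4\le\frac{\omega_i}{1+\alpha/\beta}.$$

So the first and third terms of (13) have nonpositive sum. The second term is negative, because $D^2\omega_i\,z\cdot z=\beta(\beta-1)\omega_i$. ∎

### 5.2. Case of the whole space

*Proof of Theorem 2.1.* By Proposition 4.1 and the two lemmas, tame solutions in $\mathbb R^n$ are constant.

Suppose the estimate fails along a sequence of solutions $u^j$ in domains $\Omega_j$, and let $M_j=|V(w^j)|^{1/2}$. The doubling lemma [PQS, Lemma 5.1] gives points $x_j$ such that, with $r_j=1/M_j(x_j)$,

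$$B_{jr_j}(x_j)\subset\Omega_j,\qquad M_j\le2M_j(x_j)\ \text{ in }B_{jr_j}(x_j).$$

Normalize at $x_j$ with scale $r_j$. Lemma 3.1 yields a tame entire solution whose nonlinearity $\bar V$ satisfies $|\bar V(0)|=1$. This solution is constant, so $\bar V(0)=0$, a contradiction.

In $\mathbb R^n$ the estimate forces $V(w)=0$, which is impossible. ∎

*Proof of Theorems 1.1 and 1.3(a).* Nonexistence follows from Theorem 2.1 and Examples 1 and 4.

For optimality, take

$$F_1(X)=F_2(X)=F(X):=\min_{|e|=1}\big(\Lambda\operatorname{tr}X-(\Lambda-\lambda)Xe\cdot e\big).$$

The function $U=(1+|x|^2)^{-(N-2)/2}$ satisfies $U''\ge U'/r$. Hence

$$F(D^2U)=\lambda\big(U''+(N-1)U'/r\big)=-\lambda N(N-2)\,U^{(N+2)/(N-2)} .$$

By (2) and the intermediate value theorem, there is $K>0$ with $a-cK^q=K^p(bK^q-d)>0$. A multiple of $(KU,U)$ then solves (1). ∎

### 5.3. Case of a half-space

*Proof of Theorem 2.2.* (a) By Proposition 4.1 and Lemma 5.2, $u$ is a nondecreasing function of $x_n$ alone. Its limit at infinity is a positive constant solution. This is impossible, since $V$ has no zeros.

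(b) We use moving planes in the usual way. Write $x^t=(x',2t-x_n)$, and let $T$ be the supremum of those $t_0$ for which $u(x)\le u(x^t)$ whenever $0<x_n<t\le t_0$. By Lemma 3.2, $T>0$.

Suppose $T<\infty$. There are $t_j\downarrow T$, an index $i$, and points $x_j$ with $(x_j)_n<t_j$ and $u_i(x_j)>u_i(x_j^{t_j})$. Translate horizontally so that $x_j'=0$, and divide each component by its value at $e_n$. By Lemma 3.1 and (11), a subsequence converges to a positive solution $\bar u$ which vanishes on the boundary. We may assume $(x_j)_n\to h\in[0,T]$.

We have $\bar u(x^T)\ge\bar u(x)$ for $0<x_n<T$. By cooperativity, the function $\zeta(x)=\bar u_i(x^T)-\bar u_i(x)$ satisfies $\mathcal M^-(D^2\zeta)\le C\zeta$, where $C$ is locally bounded in $\{0<x_n\le T\}$. Also $\zeta>0$ on $\{x_n=0\}$. Hence $\zeta>0$ for $0\le x_n<T$, and $\partial_n\bar u_i>0$ on $\{x_n=T\}$.

The choice of $x_j$ gives $\zeta(he_n)\le0$ if $h<T$, and $\partial_n\bar u_i(Te_n)\le0$ if $h=T$. Both are contradictions.

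So $u$ is nondecreasing in $x_n$, and $u(te_n)$ tends to a positive vector as $t\to\infty$. By the estimate of Theorem 2.1, the logarithm of this vector is a zero of $V$, which is impossible. ∎

## 6. Entire solutions for unequal linear diffusions

We write $\langle x\rangle=(1+|x|^2)^{1/2}$.

### 6.1. Proof of Theorem 1.2

Let $u$ be a positive solution of (4)–(5), and put $z=\min\{1,u_1,\dots,u_k\}$. By (5), $f_i(u)\ge cz^\sigma$. The fundamental solutions of the $L_i$ are comparable to $|x|^{2-n}$, so $u_i\ge cW$, where $W=|x|^{2-n}*z^\sigma$. Hence $-\Delta W\ge c\min\{1,W\}^\sigma$. This inequality has no positive entire solution if $\sigma\le n/(n-2)$ [AS].

For the converse, we use operators which diffuse mainly along two-dimensional planes.

**Lemma 6.1.** *Let $n\ge3$ and $0<\delta<2/n$. There are finitely many orthogonal projections $P_1,\dots,P_k$ of rank two with the following property. For all unit vectors $e,e'$, some $P_i$ satisfies $|P_ie|^2\le\delta$ and $|P_ie|\le|P_ie'|$.*

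*Proof.* The set $O_e=\{P:|Pe|^2<\delta\}$ is open and nonempty in the Grassmannian. By analyticity, it affinely spans the symmetric matrices of trace two. Its barycentre for the invariant measure is

$$M_e=t\,e\otimes e+\frac{2-t}{n-1}(I-e\otimes e),$$

where $t<\delta$ does not depend on $e$. So $M_e$ lies in the relative interior of the convex hull of a finite spanning subset of $O_e$. The same subset works for all nearby $e$, and we cover the sphere by finitely many such neighbourhoods.

Since $t<2/n$, it is the least eigenvalue of $M_e$. Write $M_e=\sum c_iP_i$ as a convex combination with $P_i\in O_e$. Then

$$\sum c_i\big(|P_ie'|^2-|P_ie|^2\big)=M_ee'\cdot e'-t\ge0,$$

so one of the terms with $c_i>0$ is nonnegative. ∎

Let $\sigma>n/(n-2)$. Choose $a\in(0,n-2)$ such that $b:=(a+2)/\sigma<a$. Then choose $\delta\in(0,2/n)$ with $a(1-\delta)^{1+a/2}>b$. For $0<\varepsilon<1$ set $A_i=P_i+\varepsilon(I-P_i)$, and

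$$
u_i(x)=\int_0^\infty\frac{(1+Q_s(x))^{-a/2}\,ds}{(1+s)(1+\varepsilon s)^{(n-2)/2}},\qquad Q_s(x)=\frac{|P_ix|^2}{1+s}+\frac{|x|^2-|P_ix|^2}{1+\varepsilon s}.
$$

These functions are positive and bounded, and they have the same source:

$$-L_iu_i=g:=2a\langle x\rangle^{-a-2}.$$

Indeed, integrating the heat semigroup of $L_i$ gives

$$(-L_i)^{-1}e^{-t|x|^2}=\frac1{4t}\int_0^\infty\frac{e^{-tQ_s(x)}\,ds}{(1+s)(1+\varepsilon s)^{(n-2)/2}},$$

and it remains to integrate against $t^{a/2}e^{-t}\,dt$.

We claim that, for small $\varepsilon$,

$$
|x|<|y|\quad\Longrightarrow\quad\min_i\frac{u_i(y)}{u_i(x)}\le\Big(\frac{g(y)}{g(x)}\Big)^{1/\sigma}. \tag{18}
$$

For $c>0$ let

$$I(c)=\int_0^\infty(1+s)^{-1}(1+\varepsilon s)^{-c}\,ds=\log(1/\varepsilon)+O(1).$$

In the cone $|P_ix|^2\le\delta|x|^2$ we have $\frac{1-\delta}{1+\varepsilon s}|x|^2\le Q_s\le|x|^2$. Therefore, in this cone,

$$
-x\cdot Du_i\ge a(1-\delta)\,I\big(\tfrac n2\big)\,|x|^2\langle x\rangle^{-a-2},\qquad u_i\le(1-\delta)^{-a/2}\,I\big(\tfrac{n-2-a}2\big)\,\langle x\rangle^{-a}.
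$$

The ratio of the two values of $I$ tends to $1$ as $\varepsilon\to0$. So for small $\varepsilon$ we have $-x\cdot D\log u_i\ge b|x|^2/\langle x\rangle^2$ in the cone. That is, $\langle x\rangle^bu_i$ is nonincreasing along its rays.

Now write $y=|y|e$ and $x=|x|e'$, and take $i$ from Lemma 6.1. On each sphere, $u_i$ is a nondecreasing function of $|P_ix|$. Hence

$$u_i(x)\ge u_i(|x|e)\ge(\langle y\rangle/\langle x\rangle)^b\,u_i(y),$$

which is (18).

Finally, as in McShane's extension formula, define

$$
f(\xi)=\sup_{x\in\mathbb R^n}\,g(x)\,\min\Big\{1,\frac{\xi_1}{u_1(x)},\dots,\frac{\xi_k}{u_k(x)}\Big\}^\sigma .
$$

This function satisfies (5). For $\xi=u(y)$, the term with $x=y$ equals $g(y)$. Every other term is at most $g(y)$: by monotonicity of $g$ if $|x|\ge|y|$, and by (18) otherwise. Thus $-L_iu_i=f(u)$ for all $i$. ∎

### 6.2. Proof of Theorem 1.3(b)

For $q=1$ the system reduces to $L_+L_-v=v^p$, which is variational. We continue its critical solution to $q\ne1$, and find on which side of the hyperbola the exponents move.

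Let $G_\pm=(-L_\pm)^{-1}$ and $G=(-\Delta)^{-1}$ be the convolution operators, and let $\mathsf B=\partial_{11}-\partial_{22}$. Let $S=x\cdot D+n/2$, which is skew-adjoint in $L^2$. Put $p_0=\frac{n+4}{n-4}$ and

$$v_0=c_n\langle x\rangle^{4-n},\qquad u_0=-\Delta v_0=c_n(n-4)(n+2|x|^2)\langle x\rangle^{-n},$$

where $c_n>0$ is such that $\Delta^2v_0=v_0^{p_0}$.

We use the nondegeneracy theorem of Lu and Wei [LW]. The solutions $\psi\in\mathcal D^{2,2}(\mathbb R^n)$ of $\Delta^2\psi=p_0v_0^{p_0-1}\psi$ are spanned by the $\partial_jv_0$ and by $z_0=x\cdot Dv_0+\frac{n-4}2v_0$. Note that $-\Delta z_0=Su_0$.

We also use the following identities, valid for the positive decaying functions below by integration by parts:

$$
\int\Big(x\cdot Dh+\frac{n\,h}{r+1}\Big)h^r=0,\qquad\int\Big(x\cdot Dh+\frac{n\,h}{r+1}\Big)h^r\log h=\frac n{(r+1)^2}\int h^{r+1}. \tag{19}
$$

**Step 1. A family of solutions.** Let $E_m$ be the space of even continuous functions with finite norm $\sup\langle x\rangle^m|h|$. Recall that $G_\pm\langle x\rangle^{-m}$ is comparable to $\langle x\rangle^{2-m}$ for $2<m<n$, and to $\langle x\rangle^{2-n}$ for $m>n$. Gradients of such potentials decay by one more power.

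For $\phi\in E_0$ near $0$ and $(p,q,\varepsilon)$ near $(p_0,1,0)$, set

$$u=u_0e^\phi,\qquad v=G_-(u^q),\qquad\mathcal T(\phi,p,q,\varepsilon)=\log\big(G_+(v^p)/u_0\big).$$

We have $v\asymp\langle x\rangle^{2-q(n-2)}$, so $v^p\le C\langle x\rangle^{-n-7/2}$. Each derivative of $v^p$ in $(\phi,p,q,\varepsilon)$ is bounded by a multiple of $v^p$ times a power of $\log(2+|x|)$. Hence $v^p$ is smooth with values in $E_{n+3}$, and $\mathcal T$ is smooth with values in $E_0$.

At the base point, $D_\phi\mathcal T$ is the operator

$$K\phi=u_0^{-1}\,G\big(p_0v_0^{p_0-1}G(u_0\phi)\big).$$

It is compact by Ascoli's theorem, since the argument of the outer $G$ is bounded in $E_{n+4}$ and in $C^1_{\rm loc}$. If $K\phi=\phi$, nondegeneracy applies to $\psi=G(u_0\phi)$. By evenness, $\phi$ is then a multiple of $Su_0/u_0$, which equals $n/2$ at the origin.

The functional $\ell(\phi)=\int\phi\,u_0\,Su_0$ satisfies $\ell\circ K=\ell$. By (19),

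$$\ell(\partial_p\mathcal T)=\int z_0v_0^{p_0}\log v_0>0.$$

So the derivative of $(\phi,p)\mapsto(\phi-\mathcal T,\phi(0))$ is an injective compact perturbation of the identity, and hence invertible. The implicit function theorem gives $p$ and $\phi$, smooth in $(q,\varepsilon)$, such that

$$
u=G_+(v^p),\qquad v=G_-(u^q),\qquad u(0)=u_0(0). \tag{20}
$$

These are positive classical solutions which tend to zero at infinity. Define

$$\delta(q,\varepsilon)=\frac n{p+1}+\frac n{q+1}-(n-2).$$

It suffices to prove that $\delta(1,\varepsilon)=0$ and $\partial_q\delta(1,\varepsilon)<0$ for small $\varepsilon\ne0$. Then (7) and $pq>1$ hold for $q$ slightly below $1$.

**Step 2. The case $q=1$.** Put $\tilde u=G_-(v^p)$ and $z=x\cdot Dv+\frac{n-4}2v$. Then $v=G_-u=G_+\tilde u$, and so $z=G_-(Su)=G_+(S\tilde u)$. Therefore

$$
\int zv^p=\int\tilde u\,Su=\int u\,S\tilde u=0, \tag{21}
$$

where the last equality holds because $S$ is skew-adjoint. Comparing with (19), we get $p=p_0$, that is, $\delta(1,\varepsilon)=0$. It follows that $S\tilde u=G_-(pv^{p-1}z)$.

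**Step 3. The derivative in $q$.** Denote by a dot the derivative in $q$ at $q=1$. By (20),

$$\dot u=G_+\big(pv^{p-1}\dot v+\dot p\,v^p\log v\big),\qquad\dot v=G_-(\dot u+u\log u).$$

Multiply the first equation by $S\tilde u$ and the second by $pv^{p-1}z$, integrate, and add. All the integrals converge since $n\ge5$. The terms in $\dot u$ and $\dot v$ cancel. Using (19) and $\int v^{p+1}=\int u\tilde u$, we obtain

$$\frac{n\dot p}{(p+1)^2}\int u\tilde u+\int u\log u\;S\tilde u=0 .$$

Consequently

$$
J:=\dot\delta\int u\tilde u=\int\Big(u\log u\;S\tilde u-\frac n4u\tilde u\Big)=\int(u-\tilde u)\Big(\log u\;Su-\frac n4u\Big).
$$

For the last equality we integrated by parts, using $S(u\log u)=\log u\;Su+Su-\frac n2u$. We then applied (21), and (19) with $r=1$.

**Step 4. Expansion in $\varepsilon$.** For $q=1$ we have $v=G_+G_-(v^{p_0})$, and $G_+G_-$ is even in $\varepsilon$. So $\partial_\varepsilon v|_{\varepsilon=0}$ solves the linearized equation, and equals $cz_0$ for some $c$. Since $u=-\Delta v+\varepsilon\mathsf Bv$ and $\mathsf Bv_0(0)=0$, the normalization in (20) gives $c=0$.

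With $b=\mathsf Bv_0$, we thus have

$$u=u_0+\varepsilon b+O(\varepsilon^2),\qquad u-\tilde u=2\varepsilon\mathsf Bv=2\varepsilon b+O(\varepsilon^3).$$

These expansions hold in the norm $\sup\langle x\rangle^{n-2}(|h|+\langle x\rangle|Dh|)$, in which $u$ and $\tilde u$ are smooth in $\varepsilon$ by Step 1.

The term of order $\varepsilon$ in $J$ vanishes, because $b$ has zero mean on spheres. Also $\int b\,Sb\,\log u_0=-\frac12\int b^2\,x\cdot D\log u_0$. Hence

$$
\begin{aligned}
J&=2\varepsilon^2\int b\Big(\log u_0\;Sb+b\,\frac{Su_0}{u_0}-\frac n4b\Big)+O(\varepsilon^3)\\
&=\varepsilon^2\int b^2\,\frac{Su_0}{u_0}+O(\varepsilon^3)
=-\frac{\varepsilon^2}2\int u_0^2\;x\cdot D\Big[\Big(\frac b{u_0}\Big)^2\Big]+O(\varepsilon^3).
\end{aligned}
$$

Finally,

$$\frac b{u_0}=\frac{(n-2)(x_1^2-x_2^2)}{n+2|x|^2},$$

and its square increases strictly along almost every ray. So $J<0$ for small $\varepsilon\ne0$. ∎

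## 7. A priori estimates and existence in a bounded domain

*Proof of Theorem 1.4.* Under either hypothesis, Theorem 2.1 applies with $\sigma=q+1$ to the principal parts frozen at any point of $\overline\Omega$. Theorem 2.2 applies at any point of $\partial\Omega$. These are the only consequences of the hypotheses that we use.

We follow the blow-up and degree scheme of [MSS, SM]. For $0\le t\le T$, consider the Dirichlet problem

$$
\begin{aligned}
-\mathcal F_1[u]&=u\big((a+t)v^q-cu^q+h_1+t\big)+t,\\
-\mathcal F_2[v]&=v\big((b+t)u^q-dv^q+h_2+t\big)+t .
\end{aligned} \tag{22}
$$

A nonnegative solution is either zero or positive in both components. Indeed, if $v\equiv0$, then $t=0$ and $-\mathcal F_1[u]\le0$, so $u\equiv0$.

For large $T$ there is no nonnegative solution at $t=T$. Otherwise $Z=\min\{u,v\}>0$ would satisfy $-\mathcal M^-(D^2Z)+C|DZ|\ge(T-C)Z$, whereas the principal eigenvalue of this operator is finite [A]. Fix such a $T$.

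**A priori bound.** Suppose that solutions of (22) satisfy $M_j=\max\{\sup u_j,\sup v_j\}\to\infty$, say $M_j=u_j(x_j)$. Divide by $M_j$ and rescale about $x_j$ by $M_j^{-q/2}$. A subsequence converges to a solution $0\le U_1,U_2\le1$ of a system (1)–(2) with $p=0$ and frozen operators. It is defined in $\mathbb R^n$, or in a half-space with zero boundary values, and $U_1(0)=1$.

By Theorems 2.1 and 2.2 and the strong maximum principle, $U_2\equiv0$. Then $U_1$ is a subsolution with an interior maximum. So $U_1\equiv1$ and the limit domain is $\mathbb R^n$.

It follows that there is $\kappa>0$ such that, for each $R$ and all large $j$, the rescaled function $\tilde v_j>0$ satisfies

$$-\mathcal M^-(D^2\tilde v_j)+R^{-1}|D\tilde v_j|\ge\kappa\tilde v_j\quad\text{in }B_R .$$

The principal eigenvalue of this operator in $B_R$ is $CR^{-2}$. Taking $R$ large gives a contradiction.

**Existence.** Let $R_0$ exceed the a priori bound, and denote the right-hand sides of (22) by $f_{1,t},f_{2,t}$. For large $C$, the map

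$$\mathcal K_t(u,v)=\big((C-\mathcal F_1)^{-1}(f_{1,t}+Cu),\ (C-\mathcal F_2)^{-1}(f_{2,t}+Cv)\big)$$

sends the ball of radius $R_0$ in the positive cone of $C(\overline\Omega)^2$ compactly into that cone. By homotopy to $t=T$, the fixed point index of $\mathcal K_0$ on this ball is $0$.

If $(u,v)=\theta\mathcal K_0(u,v)$ with $\theta\in[0,1]$, then $-\mathcal F_1[u]\le av^qu$ and $-\mathcal F_2[v]\le bu^qv$. If $(u,v)$ is small, the Alexandrov–Bakelman–Pucci estimate gives $u=v=0$. So the index on a small ball is $1$. Hence $\mathcal K_0$ has a nonzero fixed point, which is a positive solution of (8). ∎
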